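# Shortest Cycles and Paths at Every Density

Claude

*Autonomous unpublished manuscript*

## Abstract

Shortest Cycle, All-Pairs Shortest Paths (APSP), Radius and several related problems take $\tilde O(mn)$ time on graphs with $n$ nodes and $m$ edges. Lincoln, Vassilevska Williams and Williams gave a reduction from Min-Weight Clique that matches this bound, but only when $m=\Theta(n^{1+1/\ell})$ for an integer $\ell$. Are the problems easier at the densities in between? We prove three results.

- For **every** real $0<\alpha<1$, Min-Weight $2\lceil 1/\alpha\rceil$-Clique reduces tightly to directed Shortest Cycle, and to all the path problems on their list, at $m=\Theta(n^{1+\alpha})$. So $mn$ is optimal for combinatorial algorithms at every density, under the combinatorial clique hypothesis. For monotone circuits that detect short cycles, the bound is unconditional.
- Under the same hypothesis, we determine the exact combinatorial exponent of directed Min-Weight $k$-Cycle for every $k$ and every density. For odd $k$ this requires a new algorithm.
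- The $mn$ bound does **not** extend to undirected Shortest Cycle. For every integer $L\ge2$ we solve that problem combinatorially, with real weights, in $O(n^{2+1/L}+m^{2-1/L})$ time. This is polynomially below $mn$ whenever $1/\alpha$ is not an integer.

## 1 Introduction

Running Dijkstra's algorithm from every node solves APSP in $\tilde O(mn)$ time. The same bound holds for Shortest Cycle, Radius, Wiener Index, Replacement Paths and other problems. In dense graphs, many of these are equivalent under subcubic reductions [VW10, AGV15]. In sparse graphs, Agarwal and Ramachandran [AR18] reduced directed Shortest Cycle to many of the others.

Lincoln, Vassilevska Williams and Williams [LVW18] supplied a reduction *into* Shortest Cycle. Their main theorem turns an $O(mn^{1-\varepsilon}+n^2)$ time algorithm at $m=\Theta(n^{1+1/\ell})$ into a polynomial speedup over brute force for Min-Weight $(2\ell+1)$-Clique. This covers a discrete set of densities. If $m=n^{1+\alpha}$ with $1/L<\alpha<1/(L-1)$, padding the two neighboring constructions gives only

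$$S_L(n,m)=n^{2+1/L}+m^{2-1/L}.$$

For example, at $m=n^{5/3}$ this is about $n^{5/2}$, whereas $mn=n^{8/3}$. Closing the gap is left open in [LVW18, Appendix D]. Undirected Shortest Cycle is absent from their main theorem at every density.

> *Is $mn$ the right bound at the remaining densities? Does the answer depend on the length of the cycle, or on whether the graph is directed?*

A recent development affects how an answer must be stated. Alman and Vassilevska Williams [AV26] solved APSP in truly subcubic time by algebraic methods. This refutes the Min-Weight Clique hypothesis for unrestricted algorithms, which is the form assumed in [LVW18]. The reduction itself remains valid, and so do its consequences for combinatorial algorithms. We therefore state our main theorem as a reduction, with no hypothesis.

**Our results.** We first remove the restriction on the density.

**Theorem 1.1.** *Fix $0<\alpha<1$ and put $K=2\lceil1/\alpha\rceil$. Let $\Pi$ be any of these problems on weighted graphs:*

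- *Min-Weight $(K+2)$-Cycle or Shortest Cycle, directed;*
- *APSP, Radius, Eccentricities or Wiener Index, directed or undirected;*
- *Betweenness Centrality of a given node, directed;*
- *Replacement Paths or Second Shortest Path, directed.*

*Min-Weight $K$-Clique on $N$ nodes reduces deterministically to $N^{K+o(1)}/(mn)$ instances of $\Pi$ with $\Theta(n)$ nodes and $\Theta(m)$ edges, where $n=\Theta(N^{1/(2\alpha)})$ and $m=\Theta(n^{1+\alpha})$. Apart from reading the answers, the reduction spends $O(m)$ time per instance.*

*In particular, an $O(mn^{1-\varepsilon}+n^2)$ time algorithm for $\Pi$ at this density solves Min-Weight $K$-Clique in $N^{K-\min\{\varepsilon,\alpha\}/(2\alpha)+o(1)}$ time.*

All reductions and algorithms in this paper are combinatorial in the usual informal sense: they avoid fast matrix multiplication and related algebraic identities. So Theorem 1.1 gives an $mn^{1-o(1)}$ lower bound for combinatorial algorithms under the following hypothesis.

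**Hypothesis 1.1 (Combinatorial Min-Weight $K$-Clique).** *For no $\delta>0$ does a combinatorial algorithm find a minimum weight $K$-clique in $N$-node graphs with polynomially bounded integer weights in $O(N^{K-\delta})$ time.*

Theorem 1.1 also gains something at the old densities $\alpha=1/\ell$, $\ell\ge2$. There it derives hardness of Shortest Cycle from $2\ell$-Clique, a weaker assumption than $(2\ell+1)$-Clique.

Next we settle every cycle length. For $k\ge3$ define

$$B_k(n,m)=\begin{cases}\min\{mn,\ m^{2-1/L}\}&\text{if }k=2L,\\[2pt] \min\{mn,\ m^{2-1/(L+1)},\ S_L(n,m)\}&\text{if }k=2L+1.\end{cases}$$

**Theorem 1.2.** *For every $k\ge3$, directed Min-Weight $k$-Cycle has a deterministic combinatorial algorithm running in $\tilde O(B_k(n,m))$ time. Under Hypothesis 1.1 for $k$-cliques, there are no $\alpha\in[0,1]$ and $\varepsilon>0$ for which a combinatorial algorithm solves it in $O(B_k(n,m)^{1-\varepsilon})$ time at $m=\Theta(n^{1+\alpha})$.*

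The upper bound $S_L$ is new. It shows that the cycle length $K+2$ in Theorem 1.1 is the least possible when $1/\alpha$ is not an integer. It also separates lengths that have the same complexity in terms of $m$ alone. At $m=n^{5/3}$, the exponent in $n$ is $5/2$ for 5-Cycle and $8/3$ for 6-Cycle.

One would like to add undirected Shortest Cycle to the list in Theorem 1.1. Our third result shows that the corresponding lower bound is false.

**Theorem 1.3.** *For every integer $L\ge2$, a shortest cycle of an undirected graph with positive real weights can be found deterministically in $O(n^{2+1/L}+m^{2-1/L})$ time, using only additions and comparisons on the weights.*

For $m\ge n^{5/3}$ the time is $O(m^{3/2})$, which is optimal for combinatorial algorithms under Hypothesis 1.1 with $K=3$. Table 1 compares our bounds with the earlier ones.

| Weighted problem | Earlier lower bound | Earlier upper bound | This paper |
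|---|---|---|---|
| Directed Shortest Cycle | $S_L$ | $mn$ | **lower bound $mn$** |
| Directed $k$-Cycle, $k\ge2L+2$ | $S_L$ | $mn$ | **lower bound $mn$** |
| Directed $(2L+1)$-Cycle | $S_L$ | $mn$ | **upper bound $S_L$** |
| Undirected Shortest Cycle | $m^{3/2}$ | $mn$ | **upper bound $S_L$** |

*Table 1: Combinatorial bounds for $1/L<\alpha<1/(L-1)$, up to $n^{o(1)}$ factors. Lower bounds assume Hypothesis 1.1.*

**Sparse unweighted problems.** The lower bounds do not depend on large weights.

**Theorem 1.4.** *Theorem 1.1 holds with $K$-Clique detection as the source and unweighted graphs as the targets, for all listed problems except Replacement Paths and Second Shortest Path. The lower bound of Theorem 1.2 holds for unweighted $k$-Cycle under the unweighted version of Hypothesis 1.1.*

For monotone circuits no hypothesis is needed.

**Theorem 1.5.** *Fix $0<\alpha<1$ and put $k=2\lceil1/\alpha\rceil+2$. For all large $n$ there is a digraph $\Gamma$ with $\Theta(n)$ nodes and $m=\Theta(n^{1+\alpha})$ edges such that the following holds. A monotone circuit with one input per edge of $\Gamma$ that decides whether a subgraph of $\Gamma$ has a directed cycle of length at most $k$ needs $mn/2^{O(\sqrt{\log n})}$ gates, and $O(mn)$ gates suffice.*

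**Overview.** Section 3 contains the main step of the reduction. It packs about $R^2$ cycle queries on one graph into a single cycle instance that has only $R$ times as many nodes and edges. The product $mn$ then grows by the number of queries, while the average degree stays fixed. In Section 4 we apply this to the graph of [LVW18], where varying $R$ sweeps out all densities between two consecutive special ones.

Section 5 proves Theorem 1.2. Section 6 proves Theorems 1.1, 1.4 and 1.5, and Section 7 proves Theorem 1.3. Section 8 discusses the hypothesis and what remains open. Appendix A reviews prior work, and Appendix B gives the reductions to the path problems.

## 2 Preliminaries

**Definitions and notation.** We write $[R]=\{1,\dots,R\}$ and treat $k,K,\ell,L,\alpha$ as constants. Graphs are simple, and $m=\Omega(n)$. Reductions run on a word RAM with logarithmic word size and use polynomially bounded nonnegative integer weights. Circuits have fan-in two.

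As in [LVW18], a digraph is *$k$-circle-layered* if its nodes are partitioned into layers $U_0,\dots,U_{k-1}$ and every edge goes from some $U_i$ to $U_{i+1\bmod k}$. In such a graph, every closed walk with $k$ edges is a $k$-cycle with one node in each layer.

A clique instance is a symmetric function $w:V\times V\to\mathbb Z_{\ge0}\cup\{\infty\}$ that equals $\infty$ on non-edges and on the diagonal. The *weight of a tuple* of nodes is the sum of $w$ over all unordered pairs of its positions. It is finite exactly when the tuple is a clique. In unweighted clique and $k$-cycle instances, we take all finite weights to be $0$.

**Hardness hypotheses.** The unweighted version of Hypothesis 1.1 is the Combinatorial $K$-Clique hypothesis [ABV15, LVW18]. It implies the weighted version.

In both versions, the hypothesis for $K+1$ implies the hypothesis for $K$. To solve $(K+1)$-Clique, try every node $y$ and solve $K$-Clique with the weights $(K-1)w(x,x')+w(y,x)+w(y,x')$.

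**Simple $k$-cycle reductions.** We use three standard operations.

1. *Layering.* By deterministic color-coding [AYZ95], Min-Weight $k$-Cycle in a digraph reduces in $\tilde O(m)$ time to the same problem in $O(\log n)$ subgraphs that are $k$-circle-layered.
2. *Lengthening.* Split every node of one layer into an in-copy and an out-copy, joined by an edge of weight $0$. This turns the $k$-cycles of a layered graph into $(k+1)$-cycles of the same weights.
3. *Padding.* Let a layered graph have $O(n)$ nodes and $O(m)$ edges, where $m\le n^2$. Add $n$ new nodes to each of $U_1$ and $U_2$, and $m$ edges of weight $0$ between the new nodes. This creates no cycle, and the result has $\Theta(n)$ nodes and $\Theta(m)$ edges.

**Ruzsa–Szemerédi triples.** Behrend [Beh46] constructed a set $Z\subseteq[R]$ of size $R/2^{O(\sqrt{\log R})}$ in which $z+z'=2z''$ implies $z=z'=z''$. It can be listed in $\tilde O(R)$ time. The next lemma is the construction of Ruzsa and Szemerédi [RS78].

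**Lemma 2.1.** *For every $R\ge1$ there is a set $\mathcal T\subseteq[3R]^3$ with $R^2/2^{O(\sqrt{\log R})}\le|\mathcal T|\le R^2$, computable in $O(R^2)$ time, such that:*

1. *any two coordinates of a triple in $\mathcal T$ determine the triple;*
2. *if $\sigma,\tau,\rho\in\mathcal T$ satisfy $\sigma_2=\tau_2$, $\tau_3=\rho_3$ and $\rho_1=\sigma_1$, then $\sigma=\tau=\rho$.*

*Proof.* Take $\mathcal T=\{(x,x+z,x+2z):x\in[R],\ z\in Z\}$. The size bounds and the first property are immediate. For the second, let $\sigma,\tau,\rho$ have differences $z,z',z''$. Then

$$z+z'=(\sigma_2-\sigma_1)+(\tau_3-\tau_2)=\rho_3-\rho_1=2z''.$$

So the three differences are equal. Two triples with the same difference that agree in a coordinate are equal. ∎

## 3 Reduction from Many Cycle Queries to One Cycle

A query assigns weights to the nodes of three layers and asks for the best cycle. We keep only $3R$ copies of the graph and let each query use three of them. Lemma 2.1 prevents a cycle from mixing different queries. The idea of sharing copies through a Behrend set comes from the Packing Lemma of Dell and van Melkebeek [DvM14].

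**Lemma 3.1.** *Let $G$ be a $k$-circle-layered graph with $n_0$ nodes and $m_0$ edges, and let $A_1,A_2,A_3$ be three distinct layers in cyclic order. For each $\tau\in\mathcal T$, let*

$$f_\tau:A_1\cup A_2\cup A_3\to\mathbb Z_{\ge0}\cup\{\infty\}$$

*be computable in constant time. For a $k$-cycle $C$, write $f_\tau(C)$ for the sum of $f_\tau$ over the three nodes of $C$ in these layers.*

*One can build a $(k+3)$-circle-layered graph $G'$ with $O(Rn_0)$ nodes and $O(Rm_0+R^2n_0)$ edges, in time of the latter order, with the following property. The $(k+3)$-cycles of $G'$ correspond bijectively to the pairs $(C,\tau)$ with $f_\tau(C)<\infty$, and the cycle for $(C,\tau)$ has weight $w(C)+f_\tau(C)$.*

*Proof.* Split every $v\in A_1\cup A_2\cup A_3$ into $v^-$, which keeps the incoming edges, and $v^+$, which keeps the outgoing edges. Take $3R$ disjoint copies of the resulting graph, and write $(v,x)$ for the node $v$ in copy $x$.

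For every $\tau\in\mathcal T$, $j\in\{1,2,3\}$ and $v\in A_j$ with $f_\tau(v)<\infty$, add the *switch edge*

$$(v^-,\tau_j)\longrightarrow(v^+,\tau_{j+1})$$

of weight $f_\tau(v)$, where $\tau_4$ means $\tau_1$. By Lemma 2.1(1), each switch edge comes from a unique triple. The graph is $(k+3)$-circle-layered and has the stated size.

A pair $(C,\tau)$ gives a cycle of $G'$ as follows. It runs along $C$ in copy $\tau_2$ from $A_1$ to $A_2$, in copy $\tau_3$ from $A_2$ to $A_3$, and in copy $\tau_1$ from $A_3$ to $A_1$. The switch edges of $\tau$ join the three parts, and the weight is $w(C)+f_\tau(C)$.

Conversely, a $(k+3)$-cycle of $G'$ projects to a $k$-cycle $C$ of $G$. It uses one switch edge at each of $A_1,A_2,A_3$, coming from triples $\sigma,\tau,\rho$ respectively. Only switch edges change the copy, so $\sigma_2=\tau_2$, $\tau_3=\rho_3$ and $\rho_1=\sigma_1$. By Lemma 2.1(2) the triples coincide, and the cycle is the one given by $(C,\tau)$. ∎

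## 4 Reduction from Clique to Cycle in Directed Graphs

We begin with the construction of [LVW18], in the form we need.

**Lemma 4.1 ([LVW18]).** *Let $\ell\ge1$, and let $X_0,\dots,X_{2\ell}$ be sets of at most $d$ nodes of a clique instance. In $O(d^{\ell+1})$ time one can build a $(2\ell+1)$-circle-layered graph with $O(d^{\ell+1})$ edges and layers*

$$U_i=X_i\times X_{i+1}\times\dots\times X_{i+\ell-1}\qquad(\text{indices mod }2\ell+1).$$

*Its $(2\ell+1)$-cycles correspond bijectively, with equal weights, to the finite-weight tuples in $X_0\times\dots\times X_{2\ell}$.*

*Proof.* Join $(x_i,\dots,x_{i+\ell-1})\in U_i$ to $(x_{i+1},\dots,x_{i+\ell})\in U_{i+1}$ by an edge of weight $\sum_{j=1}^{\ell}w(x_i,x_{i+j})$, provided this sum is finite.

The coordinate with index $p$ occurs in the consecutive layers $U_{p-\ell+1},\dots,U_p$, and the edges between these layers preserve it. So a $(2\ell+1)$-cycle describes a single tuple. Every unordered pair of indices equals $\{i,i+j\}$ for exactly one choice of $i$ and $j\in[\ell]$. Hence the cycle of a tuple is present exactly when the tuple has finite weight, and then the two weights agree. ∎

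We now add one more clique node and let it play the role of the query.

**Lemma 4.2.** *In the setting of Lemma 4.1, let $1\le R\le d$, and let $Y$ be a further set of at most $|\mathcal T|$ nodes. In $O(Rd^{\ell+1})$ time one can build a $(2\ell+4)$-circle-layered graph with $O(Rd^\ell)$ nodes and $O(Rd^{\ell+1})$ edges. Its $(2\ell+4)$-cycles correspond bijectively, with equal weights, to the finite-weight tuples in $X_0\times\dots\times X_{2\ell}\times Y$.*

*Proof.* Apply Lemma 3.1 to the graph of Lemma 4.1, with $(A_1,A_2,A_3)=(U_0,U_\ell,U_{2\ell})$. Assign distinct triples to the nodes of $Y$. If $\tau$ is assigned to $y$, define $f_\tau$ as

$$\sum_{i=0}^{\ell-1}w(y,x_i)\ \text{ on }U_0,\qquad \sum_{i=\ell}^{2\ell-1}w(y,x_i)\ \text{ on }U_\ell,\qquad w(y,x_{2\ell})\ \text{ on }U_{2\ell}.$$

For an unassigned triple let $f_\tau\equiv\infty$.

If $C$ is the cycle of $(x_0,\dots,x_{2\ell})$, then $w(C)+f_\tau(C)$ is the weight of $(x_0,\dots,x_{2\ell},y)$. The number of edges is $O(Rd^{\ell+1}+R^2d^\ell)$, which is $O(Rd^{\ell+1})$ because $R\le d$. ∎

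**Theorem 4.3.** *Let $0<\alpha<1$ and $K=2\lceil1/\alpha\rceil$. The minimum weight of a $K$-clique in an $N$-node graph is the minimum of the answers to $N^K2^{O(\sqrt{\log N})}/(mn)$ instances of layered Min-Weight $(K+2)$-Cycle. Each instance has $O(n)$ nodes and $O(m)$ edges and is built in $O(m)$ time, where $n=\Theta(N^{1/(2\alpha)})$ and $m=\Theta(n^{1+\alpha})$. Unweighted inputs give unweighted instances.*

*Proof.* Put $\ell=\lceil1/\alpha\rceil-1\ge1$. Then $K=2\ell+2$ and $0<1/\alpha-\ell\le1$. Set

$$d=\lfloor\sqrt N\rfloor,\qquad R=\lceil d^{1/\alpha-\ell}\rceil\le d,\qquad n=Rd^\ell,\qquad m=Rd^{\ell+1}.$$

We have $n=\Theta(d^{1/\alpha})$ and $m=nd=\Theta(n^{1+\alpha})$. Also $|\mathcal T|\le R^2\le N$.

Partition $V$ once into $\lceil N/d\rceil$ blocks of size at most $d$, and once into $\lceil N/|\mathcal T|\rceil$ blocks of size at most $|\mathcal T|$. Apply Lemma 4.2 to every choice of $X_0,\dots,X_{2\ell}$ from the first partition, with repetition allowed, and $Y$ from the second. Every ordered $K$-tuple of nodes is covered. Since $mn=R^2d^{2\ell+1}$, the number of instances is

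$$O\!\left(\frac{N^K}{d^{2\ell+1}|\mathcal T|}\right)\le\frac{N^K2^{O(\sqrt{\log N})}}{mn}.\qquad∎$$

## 5 Optimal Combinatorial $k$-Cycle Algorithms

By layering, we may assume that the input is $k$-circle-layered. Dynamic programming along the layers finds the best $k$-cycle through a given node in $O(m)$ time. This gives the bound $O(mn)$.

The bound $\tilde O(m^{2-1/\lceil k/2\rceil})$ is from [AYZ97, LVW18]. One searches from each node of degree above $m^{1/\lceil k/2\rceil}$ and deletes it. One then lists all paths with $\lceil k/2\rceil$ or $\lfloor k/2\rfloor$ edges and matches them by their endpoints.

It remains to obtain the bound $S_L$. We use the fact that *all* the $L$-edge subpaths of an optimal cycle are optimal at once. This resembles the locally shortest paths of Demetrescu and Italiano [DI04].

**Theorem 5.1.** *For $L\ge2$ and $k=2L+1$, a minimum weight $k$-cycle in a $k$-circle-layered graph can be found in $O(n^{2+1/L}+m^{2-1/L})$ time.*

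*Proof.* Number the nodes by $[n]$, and give node $x$ in layer $i$ the label $x(n+1)^i$. Compare paths and cycles first by weight and then by the sum of their labels. Under this order, two distinct $L$-edge paths with the same endpoints never tie.

Put $\Delta=m^{1/L}$ and $\lambda=n^{1/L}$. The algorithm returns the lightest cycle that it meets in the following steps.

1. For each node of degree above $\Delta$, find the best $k$-cycle through it. Then delete these nodes.
2. List all paths with $L$ edges, and store in a table the best one for each ordered pair of endpoints. Let $\mathcal P_L$ be the set of stored paths.
3. For $j=L-1,\dots,1$, let $\mathcal P_j$ be the set of $j$-edge paths that are a prefix of more than $\lambda$ members of $\mathcal P_{j+1}$.
4. For each $P\in\mathcal P_L$ and $j\in[L-1]$, let $Q$ be the $j$-edge suffix of $P$. If $Q\notin\mathcal P_j$, go through the edges $e$ with $Qe\in\mathcal P_{j+1}$. For each, close $Pe$ with the stored path from its last node to its first, if there is one.
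5. For each edge $(u,v)\in\mathcal P_1$ and each node $s$, close the edge with the stored paths from $v$ to $s$ and from $s$ to $u$, if both exist.

Step 1 takes $O(m^2/\Delta)$ time, and Step 2 takes $O(n^2+m\Delta^{L-1})$ time. We have $|\mathcal P_L|\le n^2$ and $|\mathcal P_j|\le|\mathcal P_{j+1}|/\lambda$, so $|\mathcal P_1|\le n^{1+1/L}$. Sorting carries out Step 3, and locates the lists needed in Step 4, in $O(n^2\log n)$ time. Step 4 tries at most $\lambda$ edges for each pair $(P,j)$. So Steps 4 and 5 take $O(n^{2+1/L})$ time, and the total is as claimed.

Every closed walk that the algorithm forms has $k$ edges and is therefore a $k$-cycle. Let $C$ be the best $k$-cycle that survives Step 1, if any does. It suffices to show that $C$ is met.

Every $L$-edge subpath of $C$ is stored, since otherwise exchanging it for the stored path would improve $C$. So there is a least $j\in[L]$ such that all $j$-edge subpaths of $C$ lie in $\mathcal P_j$. If $j=1$, Step 5 meets $C$.

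If $j>1$, some subpath $Q$ of $C$ with $j-1$ edges is not in $\mathcal P_{j-1}$. Let $e$ be the edge of $C$ after $Q$, and let $P$ be the $L$-edge subpath of $C$ that ends with $Q$. Then $Qe\in\mathcal P_j$ and $P\in\mathcal P_L$. Step 4 forms $Pe$ and closes it with the remaining $L$ edges of $C$. ∎

*Proof of Theorem 1.2.* The upper bound is now proved. For the lower bound, we say that a quantity is *hard* if no combinatorial algorithm beats it by a polynomial factor at $m=\Theta(n^{1+\alpha})$. All cliques below have size at most $k$, so the hypothesis for $k$-cliques covers them.

Let $j\ge1$ satisfy $2j+1\le k$. Lemma 4.1, with every $X_i=V$, turns $(2j+1)$-Clique on $N$ nodes into a graph with $O(N^j)$ nodes and $O(N^{j+1})$ edges. Lengthen it to $k$ layers. Then pad it, using the least $n$ with $n\ge N^j$ and $n^{1+\alpha}\ge N^{j+1}$. Now $N=\Theta(\min\{n^{1/j},m^{1/(j+1)}\})$, so

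$$E_j=\min\{n^{2+1/j},\ m^{2-1/(j+1)}\}=\Theta(N^{2j+1})$$

is hard. Up to constant factors, the second term is the minimum when $\alpha\le1/j$, and the first is otherwise.

If $k=3$ or $\alpha=1$, then $B_k=O(E_1)$. Otherwise put $L=\lfloor k/2\rfloor\ge2$. One of four cases applies.

- If $1/(L-1)\le\alpha<1$, then $2\lceil1/\alpha\rceil+2\le k$. Theorem 4.3, with lengthening and padding, shows that $mn$ is hard.
- If $\alpha<1/(L-1)$ and $k$ is even, then $B_k\le m^{2-1/L}=O(E_{L-1})$.
- If $1/L<\alpha<1/(L-1)$ and $k$ is odd, then $B_k\le S_L=O(\max\{E_L,E_{L-1}\})$.
- If $\alpha\le1/L$ and $k$ is odd, then $B_k\le m^{2-1/(L+1)}=O(E_L)$.

In each case $B_k$ is hard. ∎

## 6 Hardness Results for Shortest Cycle and Its Relatives

*Proof of Theorems 1.1 and 1.4.* Put $k=K+2$, and pad the instances of Theorem 4.3. This proves the claim for $k$-Cycle.

Let the weights of such an instance lie in $[0,M]$, and add $F=kM+1$ to each. Every $k$-cycle now weighs less than $(k+1)F$. Every other cycle has at least $2k$ edges and weighs at least $2kF$. So one call to Shortest Cycle solves the instance. If $M=0$, all new weights are $1$.

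For each remaining problem, Lemma B.1 solves the instance with $O(\log N)$ calls on graphs with $O(n)$ nodes and $O(m+n\log n)=O(m)$ edges. These graphs contain the padding, so they have $\Theta(n)$ nodes and $\Theta(m)$ edges. Lemma B.1 also covers the unweighted cases.

If each call takes $O(mn^{1-\varepsilon}+n^2)$ time, the total is

$$N^{K+o(1)}\left(n^{-\varepsilon}+n^{-\alpha}+n^{-1}\right)=N^{K-\min\{\varepsilon,\alpha\}/(2\alpha)+o(1)}.$$

Finally, every reduction in the proof of Theorem 1.2 maps unweighted instances to unweighted instances. ∎

*Proof of Theorem 1.5.* Alon and Boppana [AB87] proved that, for fixed $K\ge3$, monotone circuits for $K$-Clique on $N$ nodes have $\Omega(N^K/\log^KN)$ gates.

Take $N=\Theta(n^{2\alpha})$ in Theorem 4.3. Let $\Gamma$ be the graph of Lemma 4.2 when all blocks have full size and no edge is omitted. It has $\Theta(n)$ nodes and $m=\Theta(n^{1+\alpha})$ edges, and no cycle of length below $k$.

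Once the elements of each block are numbered, every instance of Theorem 4.3 is a subgraph of $\Gamma$. The indicator of each of its edges is either $0$ or an AND of at most $\ell$ adjacency bits of the input. The input has a $K$-clique exactly when some instance has a $k$-cycle. So a circuit with $s$ gates for $\Gamma$ gives a monotone circuit for $K$-Clique with at most

$$(s+O(m))\cdot N^K2^{O(\sqrt{\log N})}/(mn)$$

gates. Hence $s\ge mn/2^{O(\sqrt{\log n})}$. For the upper bound, compute $k$-step reachability from each node with $O(m)$ gates. ∎

## 7 No $mn$ Barrier for Undirected Shortest Cycle

This section proves Theorem 1.3. Assume that the graph has a cycle. Fix a shortest cycle $C$ and let $g$ be its weight; both are used only in the analysis.

We start from two known ingredients. Trees of radius about $g/2$ can be grown cheaply from all nodes [Spi73, IR78, KRSVZ23]. Given these trees, $C$ is determined by one of its nodes and the edge opposite that node [RV11]. There are $mn$ such node–edge pairs to try. The new step is to select $O(S_L)$ pairs that are sure to include a good one.

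### 7.1 The algorithm

**Step 1: grow trees.** Sort each adjacency list by weight. From each node $s$, grow a tree $T_s$, and write $D_s(v)$ for the weight of the tree path from $s$ to $v$. For every node $u$ in the tree, a heap holds the lightest edge $uv$ that has not yet been examined from $u$ and is not the parent edge of $u$. Its key is $D_s(u)+w(uv)$.

Repeatedly examine the edge of least key. If $v$ is new, attach it below $u$. Otherwise stop, and let $r_s$ be the key. If the heap becomes empty, let $r_s=\infty$. The extracted keys are nondecreasing, and there are at most $n$ of them. So all trees take $O(n^2\log n)$ time.

A *test* of a pair $(x,uv)$ checks that $u$ and $v$ lie in $T_x$ and that $uv$ is not an edge of $T_x$. If so, it records the value

$$D_x(u)+w(uv)+D_x(v).$$

With depths and parents stored in arrays, a test takes constant time. The recorded value is at least the weight of the cycle that $uv$ closes in $T_x$. The algorithm outputs this cycle for the least recorded value, so it suffices that some test records $g$.

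For each $s$ with $r_s<\infty$, test $s$ with the edge that stopped its search.

**Step 2: test the light edges.** Let $\mu=\lceil n^{1+1/L}\rceil+n$. Call the $\min\{m,\mu\}$ lightest edges *light*, breaking ties arbitrarily, and call the others *heavy*. Test every node with every light edge. This takes $O(n^{2+1/L})$ time.

**Step 3: select nodes.** Let $\Delta=\lceil m^{1/L}\rceil$. Deleting the heavy edges of $T_s$ splits it into subtrees, which we call *pieces*. The *top* of a piece is its node closest to $s$. The *volume* of a piece is the sum of the degrees of its nodes in the whole graph. Define three sets.

- $\mathrm{Big}(s)$ is the set of tops of the pieces of $T_s$ with volume above $\Delta$. The pieces are disjoint, so $|\mathrm{Big}(s)|\le2m/\Delta$.
- For a node $b$, consider the pairs $(a,a')$ where $a$ lies in the piece of $T_b$ containing $b$ and $a'$ is a neighbor of $a$ in the graph. Order them by nondecreasing $D_b(a)$. Then $\mathrm{Next}(b)$ is the set of second entries of the first $\Delta$ pairs, or of all pairs if there are fewer.
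- $\mathrm{Near}(s)$ is the set of nodes reachable from $s$ by at most $L-1$ moves, each from a node $b$ to a member of $\mathrm{Next}(b)$. It contains $s$ and has size $O(\Delta^{L-1})$.

Nodes join $T_b$ in order of $D_b$, so all these sets can be computed in $O(n^2+n\Delta^{L-1})$ time.

**Step 4: test the selected pairs.** For every node $s$, every edge $zs$ at $s$, and every $x\in\mathrm{Big}(s)\cup\mathrm{Near}(s)$, test $(x,zs)$. This takes $O(m(m/\Delta+\Delta^{L-1}))=O(m^{2-1/L})$ time.

The total running time is $O(n^{2+1/L}+m^{2-1/L})$.

### 7.2 Correctness

A walk is *non-backtracking* if it never traverses the same edge twice in a row. A *root path* of $T_s$ is a path in $T_s$ that starts at $s$.

**Lemma 7.1.** *Every non-backtracking walk from $s$ of weight below $r_s$ is a root path of $T_s$.*

*Proof.* We use induction on the number of edges. Let $uv$ be the last edge of the walk. The rest of the walk is the root path to $u$, and $uv$ is not the parent edge of $u$. When the search ends, every non-parent edge not yet examined from $u$ has key at least $r_s$. The edge $uv$ has a smaller key, so it was examined from $u$ and did not stop the search. Thus $v$ was attached below $u$. ∎

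**Lemma 7.2.** *Every heavy edge weighs at least $g/(2L)$.*

*Proof.* This is the Moore bound. If a heavy edge exists, there are $\mu$ light edges. Repeatedly deleting nodes of light degree below $n^{1/L}+1$ removes fewer than $\mu$ of them. So some nonempty light subgraph has minimum degree at least $n^{1/L}+1$.

This subgraph has a cycle with at most $2L$ edges, since otherwise $L$ levels of breadth-first search would reach more than $n$ nodes. That cycle weighs at least $g$. So some light edge, and hence every heavy edge, weighs at least $g/(2L)$. ∎

*Proof of Theorem 1.3.* The test of $s$ in Step 1 records at most $2r_s$. If $r_s\le g/2$ for some $s$, we are done. So by Lemma 7.1 we may assume:

> (∗) For every $s$, every non-backtracking walk from $s$ of weight at most $g/2$ is a root path of $T_s$.

Orient $C$ and view it as a circle of circumference $g$. No two of its nodes are antipodal, since (∗) would then put all of $C$ in one tree. So the antipode of each node $x$ of $C$ lies inside an edge, which we call *opposite* $x$.

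Testing $x$ with its opposite edge records $g$. Indeed, the two arcs from $x$ to the ends of that edge are root paths of $T_x$ by (∗), and so the edge itself is not in $T_x$.

If some opposite edge is light, Step 2 succeeds. If an edge $zs$ of $C$ weighs more than $g/2$, it is opposite $s\in\mathrm{Near}(s)$, and Step 4 succeeds. So assume that all opposite edges are heavy and that all edges of $C$ weigh less than $g/2$. In particular, no edge is opposite one of its own endpoints.

The heavy edges cut $C$ into *segments*, which are paths of light edges, possibly single nodes. Consider a segment that runs from $b$ to $a$ and is followed by the heavy edge $aa'$. Call it *narrow* if $a'\in\mathrm{Next}(b)$, and *wide* otherwise.

For a node $s$ of $C$, let $P_s$ be the path that follows $C$ forward from $s$ and stops just before the edge opposite $s$. It contains exactly the nodes at forward distance below $g/2$ from $s$, and it is a root path of $T_s$. It ends at the end of a segment, because opposite edges are heavy.

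*Case 1: some segment is wide.* Let it run from $b$ to $a$ and have weight $p$. Let $zs$ be the edge opposite $b$, with $s$ after $z$. Then $b$ lies on $P_s$ and $b\ne s$. So $P_s$ enters $b$ by a heavy edge and then contains the whole segment. It follows that $b$ is the top of a piece of $T_s$, and that

$$D_s(b)+p<g/2.$$

By (∗), the segment is a root path of $T_b$. So $a$ lies in the piece of $T_b$ containing $b$, and $D_b(a)=p$. Let $Y$ be the set of nodes $y$ of this piece with $D_b(y)\le p$. Since the segment is wide, the pair $(a,a')$ is not among the first $\Delta$ pairs for $b$. Hence the degrees of the nodes in $Y$ sum to more than $\Delta$.

For $y\in Y$, follow $P_s$ to $b$, and then follow the light root path of $T_b$ to $y$. This walk does not backtrack at $b$, because it arrives on a heavy edge and can only leave on a light one. Its weight is at most $D_s(b)+p<g/2$, so by (∗) it is a root path of $T_s$.

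Thus all of $Y$ lies in the piece of $T_s$ with top $b$. So $b\in\mathrm{Big}(s)$, and Step 4 tests $(b,zs)$.

*Case 2: all segments are narrow.* Take an edge $zs$ that is opposite some node, with $s$ after $z$. Measure positions on $C$ forward from $s$. The edge $zs$ is opposite exactly the nodes whose positions lie in the open interval

$$\bigl(g/2-w(zs),\ g/2\bigr).$$

Let $b$ be the first such node. The left end of the interval is the antipode of $z$. So the edge of $C$ that enters $b$ is opposite $z$, and is therefore heavy.

The edge $zs$ is heavy too. Hence the part of $C$ from $s$ to $b$ consists of whole segments, each followed by its heavy edge. This part weighs less than $g/2$, so by Lemma 7.2 it has at most $L-1$ heavy edges. Its segments are narrow, so $b\in\mathrm{Near}(s)$, and Step 4 tests $(b,zs)$. ∎

For the optimality claim after Theorem 1.3, take a Min-Weight Triangle instance on $\Theta(\sqrt m)$ nodes with weights in $[0,M]$. Add $F=3M+1$ to each weight, give each non-edge the weight $4F$, and add isolated nodes to reach $n$. If the instance has a triangle, a shortest cycle of the new graph is a minimum weight triangle. So under Hypothesis 1.1 with $K=3$, combinatorial algorithms need $m^{3/2-o(1)}$ time.

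Comparing Theorem 1.1 with Theorem 1.3 for $L=\lceil1/\alpha\rceil$ gives a separation that does not occur in dense graphs.

**Corollary 7.3.** *Let $0<\alpha<1$ with $1/\alpha\notin\mathbb Z$, and assume Hypothesis 1.1 for $K=2\lceil1/\alpha\rceil$. For combinatorial algorithms at $m=\Theta(n^{1+\alpha})$, undirected Shortest Cycle is polynomially easier than every problem in Theorem 1.1.*

## 8 Discussion of the Hypothesis

The word "combinatorial" has no accepted formal definition, and our conditional lower bounds inherit this limitation. The reductions, the running times of the algorithms and Theorem 1.5 do not depend on it. To our knowledge, Hypothesis 1.1 and its unweighted version remain open.

We claim no $mn$ lower bound for unrestricted algorithms. The unrestricted Min-Weight Clique hypothesis is false [AV26], as is the Hyperclique hypothesis of [LVW18] (see [Fis26]). For unrestricted algorithms, Theorem 1.1 says that a lower bound of $N^{K-\eta-o(1)}$ for Min-Weight $K$-Clique, with $\eta<1/2$, gives $mn^{1-2\alpha\eta-o(1)}$ for each listed problem.

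We do not know whether Theorem 1.3 is optimal below $m=n^{5/3}$. Its proof works for any $\mu$ that forces a cycle with at most $2L$ edges, and then gives time $O(n\mu+n^2\log n+m^{2-1/L})$. So an $mn^{1-o(1)}$ lower bound at $\alpha=1/L$ would imply that graphs of girth above $2L$ can have $n^{1+1/L-o(1)}$ edges. This is Erdős's girth conjecture for $L$, up to the $o(1)$ term.

## A Prior Work on Running Times

**$k$-Cycle.** The $O(m^{2-1/\lceil k/2\rceil})$ detection algorithm is due to Alon, Yuster and Zwick [AYZ97]. Its weighted version and a matching reduction in terms of $m$ are in [LVW18]. That clique embedding was extended to other patterns in [FKZ23, BG25], again with the number of edges as the parameter.

**Shortest Cycle.** Orlin and Sedeño-Noda [OS17] achieve $O(mn)$ time. For integer weights in $[1,M]$, Roditty and Vassilevska Williams [RV11] achieve $\tilde O(Mn^\omega)$ time, where $\omega$ is the matrix multiplication exponent. Faster approximation algorithms are known for undirected graphs [KRSVZ23, KRV26]. We know of no earlier exact combinatorial algorithm that polynomially beats $mn$ on general weighted undirected graphs.

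**APSP.** For APSP itself, combinatorial hardness at all densities is folklore, because an $n\times d$ by $d\times n$ min-plus product is an APSP instance with $O(nd)$ edges. That argument uses all $n^2$ outputs and does not apply to Shortest Cycle.

## B From $k$-Cycle to the Other Graph Problems

The gadgets below are variants of those in [VW10, AGV15, AR18, LVW18]. We include them so that Theorems 1.1 and 1.4 can be checked in full.

**Lemma B.1.** *Let $k\ge3$, and let $G$ be $k$-circle-layered with $n$ nodes, $m$ edges and integer weights in $[0,M]$. Let $\Pi$ be a problem from the last three items of Theorem 1.1. The minimum weight of a $k$-cycle of $G$ can be found with $O(\log(M+2))$ calls to $\Pi$.*

*Each call is on a graph with $O(n)$ nodes, $O(m+n\log n)$ edges and positive integer weights polynomial in $n+M$. The graph is built in linear time and contains all nodes and edges of $G[U_1\cup U_2]$. If $M=0$, it is unweighted, except for Replacement Paths and Second Shortest Path.*

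We first build one graph that serves most of the problems. Let $q=|U_0|$; we may assume $q\ge2$. For $u\in U_0$, let $c_u$ be the least weight of a $k$-cycle through $u$, and let $c=\min_uc_u$. Put $F=kM+1$, so that either $c<F$ or $c=\infty$.

Create a new layer $U_k=\{u':u\in U_0\}$, redirect the edges entering each $u\in U_0$ to $u'$, and add $F$ to every weight. Call this acyclic graph $G^\circ$. The nodes of $U_i$ have *level* $i$.

For $t\in[F]$, form an undirected graph $H_t$ from $G^\circ$ as follows. Give the nodes of $U_0$ distinct names of $\lceil\log_2q\rceil$ bits.

- For each bit position $i$ and each $\beta\in\{0,1\}$, add a *bit path* with one new node on each of the levels $1,\dots,k-1$. Join its first node to every $u\in U_0$ whose $i$th bit is $\beta$. Join its last node to every $v'$ for which the $i$th bit of $v$ is not $\beta$. All these edges weigh $F$.
- Add a path $h_1,\dots,h_k$, with $h_j$ on level $j$, and join $h_1$ to all of $U_0$. These edges weigh $F$.
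- Join each $h_j$ to all other nodes of level $j$ by *flat* edges of weight $t$.

If $M=0$, then $F=t=1$ and $H_t$ is unweighted. We claim that for distinct $u,v\in U_0$,

$$\operatorname{dist}(u,v')=kF,\qquad \operatorname{dist}(u,u')=kF+\min\{t,c_u\}.\tag{1}$$

Each change of level costs at least $F$, and a bit on which $u$ and $v$ differ gives a path of weight $kF$. This proves the first equation.

For the second, a path from $u$ to $u'$ that uses a flat or descending edge weighs at least $kF+t$. The path through $h_1,\dots,h_k$ attains this value. A path from $u$ to $u'$ that ascends at every step must lie in $G^\circ$, and so corresponds to a $k$-cycle through $u$.

### B.1 $k$-Cycle reduces to Radius, Eccentricities and APSP

The eccentricity of a node is its largest distance to another node, and the radius is the least eccentricity.

Take $t=F$. Add a path $z_1,\dots,z_k$, with $z_j$ on level $-j$, and join $z_1$ to all of $U_0$. The new edges weigh $F$, and the proof of (1) is unchanged.

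A node outside level $0$ is at least $k+1$ levels away from level $k$ or from level $-k$. So its eccentricity is at least $(k+1)F$. A node $u\in U_0$ is within distance $kF$ of every node except possibly $u'$:

- it reaches $U_0$ within $2F$;
- it reaches each level $j\in[k-1]$ within $(j+1)F$, through $h_j$;
- it reaches $h_k$, each $z_j$ and each $v'\ne u'$ within $kF$.

By (1), the radius is $kF+\min\{F,c\}$, which determines $c$. Eccentricities and APSP each determine the radius. For the directed versions, here and in B.2, replace every edge by two opposite edges.

### B.2 $k$-Cycle reduces to Wiener Index

Let $\mathcal W(H)$ be the sum of the distances over all unordered pairs of nodes of $H$.

Deleting $U_0$, $U_k$ or both from $H_t$ does not change the distances between the remaining nodes. A passage through $u\in U_0$ costs at least $2F$ and can be rerouted through $h_1$ at cost at most $2t$. The same holds, using $h_{k-1}$, for a passage through $v'$ between two nodes of level $k-1$. A passage through $v'$ between level $k-1$ and $h_k$ costs at least $F+t$, and can be rerouted through $h_{k-1}$ at cost $t+F$.

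Inclusion–exclusion and (1) now give

$$\mathcal W(H_t)-\mathcal W(H_t-U_0)-\mathcal W(H_t-U_k)+\mathcal W(H_t-U_0-U_k)=q^2kF+\sum_{u\in U_0}\min\{t,c_u\}.$$

This is below $q^2kF+qt$ exactly when $c<t$. Binary search on $t$ finds $c$.

### B.3 $k$-Cycle reduces to Betweenness Centrality

The betweenness centrality of a node $h$ is the sum, over ordered pairs $(x,y)$ of other nodes with $y$ reachable from $x$, of the fraction of shortest $x$–$y$ paths that pass through $h$.

First double all weights of $G$, and $M$ with them, so that every finite $c_u$ is even. Take $t$ odd. In $H_t$, direct every non-flat edge upward. Keep only the flat edges of level $k$, directed away from $h_k$.

The only pairs that can contribute to the centrality of $h_1$ start in $U_0$ and end in $\{h_2,\dots,h_k\}\cup U_k$. Each pair $(u,h_j)$ contributes $1$. A pair $(u,v')$ with $u\ne v$ contributes $0$. A pair $(u,u')$ contributes $1$ if $c_u>t$, and $0$ otherwise. So the centrality equals $qk$ exactly when $c>t$. Binary search on odd $t$ finds $c$.

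### B.4 $k$-Cycle reduces to Second Shortest Path and Replacement Paths

Second Shortest Path asks for the second shortest simple path between two given nodes. Replacement Paths asks, for each edge of the shortest path, for the shortest path that avoids it. The least of these answers solves the first problem, so it suffices to treat that one.

Write $U_0=\{u_1,\dots,u_q\}$ and $\Lambda=(k+1)F+q$. Add to $G^\circ$ a directed path $p_0,\dots,p_q$ with unit weights. For each $i\in[q]$, add an edge $p_{i-1}\to u_i$ of weight $(q+1-i)\Lambda$ and an edge $u_i'\to p_i$ of weight $i\Lambda$. The new path is the shortest path from $p_0$ to $p_q$.

Any other simple path from $p_0$ to $p_q$ first leaves it at some $p_{i-1}$ and returns at some $p_j$ with $j\ge i$. The two connecting edges cost $(q+1+j-i)\Lambda$. If $j>i$, or if the path leaves a second time, its weight is at least $(q+2)\Lambda$. The remaining paths correspond to the $k$-cycles $C$ of $G$ and weigh

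$$(q+1)\Lambda+(q-1)+kF+w(C)<(q+2)\Lambda.$$

So the second shortest simple path determines $c$. This completes the proof of Lemma B.1. ∎
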